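\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exa}[thm]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\bk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Gromov's ellipticity of Fano threefolds and conic bundles]{Gromov's ellipticity of Fano threefolds\\ and conic bundles}
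\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification.} Primary 14J45, 14M20; Secondary 14E07, 32Q56}
\keywords{Gromov ellipticity, spray, Fano threefold, conic bundle, Gushel--Mukai variety}

\begin{abstract}
We prove algebraic ellipticity in the sense of Gromov for all smooth Fano threefolds in 100 of the 105 deformation families, for all smooth Gushel--Mukai varieties of dimension at least 3, and for all smooth conic bundles over $\PP^n$ with discriminant of degree at most 8.
\end{abstract}
\maketitle

\section{Introduction}\label{int}

We work over an algebraically closed field $\bk$ of characteristic zero, and ``elliptic'' stands for algebraically elliptic in the sense of Gromov (Definition \ref{pre.d1}). Every elliptic variety is unirational. The central problem of the subject, which goes back to Gromov \cite[3.5.B$''$]{Gro89}, is whether the converse holds for smooth complete varieties (see the survey \cite{Zai25}). Complete stably uniformly rational varieties are elliptic by \cite{AKZ24}, and Kaliman \cite{Kal24} extended this to all nontrivial principal $\G_m$-bundles over them. The rational case has since been settled by Banecki \cite{Ban24} (see \cite{Kal26} for non-projective varieties).

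\begin{thm}\label{int.t1}
Every smooth complete rational variety is elliptic.
\end{thm}

Thus, the problem now starts with irrational threefolds, and first of all with Fano threefolds and conic bundles. Smooth Fano threefolds form 105 deformation families, 88 of which consist of rational varieties. For the other 17 families the following is known by the work of Dvorsky, Kaliman and Zaidenberg \cite{KZ24b, DKZ26a, DKZ26b, Zai26a}. Here and below we use the Mori--Mukai numbering \cite{MM81}.

\begin{thm}\label{int.t2}
Smooth cubic threefolds, smooth quartic double solids, smooth members of family $3.1$, and general members of family $2.6$ are elliptic.
\end{thm}

This suggests the following question.\\

{\bf Question 1.} {\em Which smooth Fano threefolds and which conic bundles are elliptic?}\\

Our main result answers the first part for all but five families, with no genericity assumptions.

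\begin{thm}\label{int.t3}
Let $X$ be a smooth Fano threefold which is not
\begin{itemize}
\item[(a)] a prime Fano threefold of genus $2$, $3$ or $4$, or
\item[(b)] a del Pezzo threefold of degree $1$ or its blowup from family $2.1$.
\end{itemize}
Then $X$ is elliptic, and so is every smooth complete variety that admits a birational morphism onto $X$.
\end{thm}

For the general members of four of the five excluded families we are not aware of a published proof even of unirationality (cf.\ \cite{Mas26}). The fifth family consists of the intersections of a quadric and a cubic in $\PP^5$. The proof of Theorem \ref{int.t3} rests on the next two results, which are not restricted to dimension 3.

\begin{thm}\label{int.t4}
Let $X$ be a smooth projective variety and $X\to\PP^n$, $n\ge 2$, be a flat conic bundle whose discriminant has degree at most $8$. Then $X$ is elliptic.
\end{thm}

\begin{thm}\label{int.t5}
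Every smooth Gushel--Mukai variety of dimension at least $3$ is elliptic.
\end{thm}

The bound in Theorem \ref{int.t4} is the one under which conic bundles over $\PP^2$ are known to be unirational \cite{Mel14, KM17}. Theorem \ref{int.t5} was known for general ordinary Gushel--Mukai fourfolds \cite{Zai26b} and in dimensions 5 and 6, where these varieties are rational \cite{DK18}.

Let us describe the approach. In \cite{KZ24b} and \cite[Section 2]{DKZ26a} sprays are produced from a family of birational involutions that takes a given point to a general one. In Section \ref{pre} we extract from this argument a property of the local ring of a point, which we call \emph{mobility}. A smooth complete variety with only mobile points is elliptic. In Section \ref{bir} we show that $x$ is mobile whenever some birational map is regular at $x$ and sends $x$ to a mobile point. The map need not be invertible at $x$, and no control of its indeterminacy locus is needed. Hence, for each point we may choose a convenient birational model and a convenient involution.

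All our involutions, apart from the classical ones on cubics, have the form $y\mapsto 2o-y$ on a family of curves of genus one. On Gushel--Mukai varieties and on threefolds of genus 8 such curves are supplied by the Mukai bundle (Section \ref{ell}). On a conic bundle they have to be constructed (Section \ref{con}). We draw an elliptic bisection through $x$ over a line in the base and make it anticanonical by elementary transformations. The bound on the discriminant then forces this curve to deform together with the line. The argument applies to every point, including the points of non-reduced fibers. Theorem \ref{int.t3} is deduced in Section \ref{main}.

\section{Preliminaries}\label{pre}

\begin{defi}\label{pre.d1}
A smooth variety $X$ is \emph{elliptic} if there are a vector bundle $E\to X$ and a morphism $s:E\to X$ such that, for every $x\in X$, the restriction of $s$ to the fiber $E_x$ sends $0$ to $x$ and has surjective differential at $0$. A \emph{local spray at $x$} is a morphism $s:U\times\A^1\to X$, where $U$ is an open neighborhood of $x$, such that $s(x',0)=x'$ for all $x'\in U$. Its \emph{velocity} is the vector $\partial_ts(x,0)\in T_xX$.
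\end{defi}

Gromov's localization lemma and the equivalence of ellipticity and subellipticity \cite{KZ24a} give the following criterion \cite[Lemma 2.5]{KZ24b}.

\begin{prop}\label{pre.p1}
A smooth variety $X$ is elliptic if for every $x\in X$ the velocities of local sprays at $x$ span $T_xX$.
\end{prop}

Throughout the paper $P$ denotes a smooth projective rationally connected variety.

\begin{defi}\label{pre.d2}
A point $x$ of a smooth variety $X$ is \emph{mobile} if there are $P$, a point $u_0\in P$, a smooth variety $Y$, and rational maps
\[\alpha:P\times X\dashrightarrow Y,\qquad \beta:P\times Y\dashrightarrow X\]
such that
\begin{itemize}
\item[(i)] $\alpha$ is regular at $(u_0,x)$ and $\beta$ is regular at $(u_0,\alpha(u_0,x))$;
\item[(ii)] $\beta(u,\alpha(u,x'))=x'$ for all $(u,x')$ near $(u_0,x)$;
\item[(iii)] the map $P\dashrightarrow Y$, $u\mapsto\alpha(u,x)$, is dominant.
\end{itemize}
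\end{defi}

Mobility depends only on the local ring $\cO_{X,x}$. The conditions remain valid if $u_0$ is replaced by a general point of $P$.

\begin{defi}\label{pre.d3}
A rational map $\tau:P\times X\dashrightarrow X$ is a \emph{birational family} if $(u,y)\mapsto(u,\tau(u,y))$ is a birational self-map of $P\times X$. It \emph{moves} a point $x\in X$ if $\tau$ is regular at $(u,x)$ for general $u\in P$ and the map $u\mapsto\tau(u,x)$ is dominant.
\end{defi}

\begin{lem}\label{pre.l1}
Let $X$ and $X'$ be smooth varieties and $x\in X$.

{\rm (1)} Every point of $\A^m$ is mobile. If $x$ and $x'\in X'$ are mobile, then so is $(x,x')\in X\times X'$.

{\rm (2)} Let $\iota:X\dashrightarrow X'$ be regular at $x$, let $\rho:X'\dashrightarrow X$ be regular at $\iota(x)$, and let $\rho\circ\iota=\id$. If $\iota(x)$ is mobile, then so is $x$.

{\rm (3)} If a birational family $\tau$ moves some point of $X$, then all points of a dense open subset of $X$ are mobile.
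\end{lem}

\begin{proof}
For $\A^m$ take $P=\PP^m\supset\A^m$, $\alpha(u,v)=v+u$ and $\beta(u,v)=v-u$. For a product take the product of the data. In (2) precompose $\alpha$ with $\iota$ and postcompose $\beta$ with $\rho$.

In (3) the partial differential $\partial_u\tau$ is surjective at some point by generic smoothness. Hence, there is a dense open subset of $P\times X$ on which $\partial_u\tau$ is surjective and $(u,y)\mapsto(u,\tau(u,y))$ is an open embedding. Every point of its projection to $X$ is mobile, with $\alpha=\tau$ and $\beta$ given by the inverse map.
\end{proof}

\begin{exa}\label{pre.e1}
By \cite[Theorem 1.8]{Ban24} every point of a smooth rational variety has a neighborhood which is a retract of an open subset of an affine space. Thus, all such points are mobile.
\end{exa}

The proof of the next statement follows that of the ellipticity criterion in \cite[Section 2]{DKZ26a}.

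\begin{prop}\label{pre.p2}
Let $x$ be a mobile point of a smooth complete variety $X$. Then $T_xX$ is spanned by the velocities of local sprays at $x$ that extend to morphisms $U\times\PP^1\to X$. In particular, if all points of $X$ are mobile, then $X$ is elliptic.
\end{prop}

\begin{proof}
Since $X$ is complete, the indeterminacy locus $Z\subset P\times Y$ of $\beta$ has codimension at least 2. Hence, for general $y\in Y$ its fiber $Z_y$ has codimension at least 2 in $P$. By (iii) we can choose $u_0$ so that this holds for $y=\alpha(u_0,x)$ and $\partial_u\alpha(u_0,x)$ is surjective. By (i) we have $u_0\notin Z_y$.

There is a very free curve $f:\PP^1\to P$ with $f(0)=u_0$, and its general deformation with the same value at $0$ avoids $Z_y$ \cite[IV.3.9 and II.3.7]{Kol96}. Since $H^1(\PP^1,f^*T_P(-2))=0$, the vectors $f'(0)$ of these deformations span $T_{u_0}P$. For such $f$ put
\[s(x',t)=\beta\bigl(f(t),\alpha(u_0,x')\bigr).\]
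This map is regular along $x\times\PP^1$ and, therefore, on $U\times\PP^1$ for a neighborhood $U$ of $x$. By (ii) it is a local spray. Its velocity is $\partial_u\beta(u_0,y)f'(0)$. Differentiating (ii) we get
\[\partial_y\beta\circ\partial_x\alpha=\id,\qquad \partial_u\beta=-\partial_y\beta\circ\partial_u\alpha.\]
Thus, $\partial_u\beta(u_0,y)$ is surjective and the velocities span $T_xX$. The last statement follows from Proposition \ref{pre.p1}.
\end{proof}

\section{Birational morphisms}\label{bir}

Ellipticity of blowups was established for some special classes of varieties in \cite{Gro89, LT17, KKT18}. We show that mobility is inherited under arbitrary birational morphisms. The idea of correcting a rational retraction by an approximation along a divisor comes from \cite{Ban24}. Here a spray replaces the linear structure of the affine space. We start with a relative version of the presentation lemmas of Lindel and Gabber (cf.\ \cite{Lin81, CHK97}).

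\begin{lem}\label{bir.l1}
Let $\Omega\to Y$ be a smooth morphism of smooth varieties of relative dimension $n\ge1$ which sends $\omega$ to $y$. Let $R=\cO_{Y,y}$, $B=\cO_{\Omega,\omega}$, $A=\cO_{Y\times\A^n,(y,0)}$, and $f\in\fm_B\setminus\fm_RB$. Then there is a faithfully flat local homomorphism of $R$-algebras $A\to B$ such that $A\to B/fB$ is surjective.
\end{lem}

\begin{proof}
Replacing $f$ by $f^2$ we may suppose that $f\in\fm_B^2$. Choose $z_1,\dots,z_n\in\fm_B$ which form a regular system of parameters of $B/\fm_RB$ and are such that $f\notin(\fm_R,z_1,\dots,z_{n-1})B$. A general linear change of any regular system has this property. Let $(R',\fm')$ be the localization of $R[T_1,\dots,T_{n-1}]$ at $(\fm_R,T_1,\dots,T_{n-1})$, and map it to $B$ by $T_i\mapsto z_i$. For $\bar B=B/fB$ we have
\[\bar B/\fm'\bar B\simeq\bk[z_n]/(z_n^r),\qquad r\ge2.\]
By Zariski's main theorem $\bar B=D_\fn$, where $D$ is a finite $R'$-algebra and $\fn$ is a maximal ideal of $D$. The Artinian ring $D/\fm'D$ splits as $\bar B/\fm'\bar B\times D'$. Choose $\theta\in D$ with image $(z_n,1)$ in this product.

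Then $\fn$ is the only prime of $D$ over the maximal ideal $\fn_0=(\fm',\theta)$ of the subalgebra $R'[\theta]\subset D$. Hence, $\bar B$ is finite over $R'[\theta]_{\fn_0}$. Since $\bar B/\fn_0\bar B=\bk$, the map $R'[\theta]_{\fn_0}\to\bar B$ is surjective by Nakayama's lemma.

Let $z\in B$ lift the image of $\theta$ in $\bar B$. Since $r\geq 2$, we have $\fm_B=(\fm',z)B$. Extend $R'\to B$ to $A$ by $T_n\mapsto z$. Then $A\to\bar B$ is surjective. The rings $A$ and $B$ are regular of the same dimension with residue field $\bk$, and $\fm_AB=\fm_B$. So $A\to B$ induces an isomorphism of completions and is faithfully flat.
\end{proof}

\begin{thm}\label{bir.t1}
Let $\varphi:X\dashrightarrow Y$ be a birational map of smooth complete varieties which is regular at $x$. If $y=\varphi(x)$ is mobile, then so is $x$.
\end{thm}

\begin{proof}
Let $n=\dim X\geq 1$. By Lemma \ref{pre.l1} it suffices to present the germ $(X,x)$ as a retract of the germ $(Y\times\A^n,(y,0))$.

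Composing $n$ local sprays from Proposition \ref{pre.p2} we get a rational map $s:Y\times\A^n\dashrightarrow Y$ regular at $(y,0)$ such that $s(y',0)=y'$ and the map $(y',t)\mapsto(y',s(y',t))$ is \'etale on a neighborhood $V$ of $(y,0)$. Now replace $X$ and $Y$ by affine neighborhoods of $x$ and $y$, and shrink $V$, so that $\varphi$ and $s|_V$ are morphisms to $Y$. Identifying the function fields we can write
\[\bk[X]=\bk[Y][a_1/a_0,\dots,a_m/a_0],\qquad a_i\in\bk[Y],\quad a_0\neq0.\]
Consider the fiber product
\[\Omega=\{(y',t,x')\in V\times X\mid s(y',t)=\varphi(x')\}\]
near the point $\omega=(y,0,x)$. It is \'etale over $Y\times X$ and, thus, smooth over $Y$ via $y'$. Let $R$, $A$, $B$ be as in Lemma \ref{bir.l1}. Let $\sigma:\bk[X]\to B$ be induced by the projection to $X$, and put $h=\sigma(a_0)$. The germ at $\omega$ of the fiber $\{y'=y\}$ is \'etale over $X$. It also dominates $\A^n$, because $\varphi$ is dominant. Hence, $f=h^2t_1$ belongs to $\fm_B\setminus\fm_RB$.

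Embed $A$ in $B$ by Lemma \ref{bir.l1} and choose $t_i'\in\fm_A$ with $t_i'\equiv t_i \bmod fB$. Define $\sigma':\bk[Y]\to A$ by $\sigma'(a)=a(s(y',t'))$. Since $\sigma(a)=a(s(y',t))$, we have $\sigma'(a)\equiv\sigma(a) \bmod fB$. In particular,
\[\sigma'(a_0)=h(1+ht_1b_0),\qquad \sigma'(a_i)=h\bigl(\sigma(a_i/a_0)+ht_1b_i\bigr)\]
for some $b_i\in B$. Therefore, $\sigma'(a_0)$ is nonzero and divides $\sigma'(a_i)$ in $B$. By faithful flatness it does so in $A$. Thus, $\sigma'$ extends to a homomorphism $\bk[X]\to A$, and the same formulas show that $\sigma'\equiv\sigma \bmod t_1B$ on $\bk[X]$.

The section $x'\mapsto(\varphi(x'),0,x')$ of $\Omega\to X$ defines a local homomorphism $\varepsilon:B\to\cO_{X,x}$ with $\varepsilon(t_1)=0$. Hence, $\varepsilon\circ\sigma'=\varepsilon\circ\sigma$ is the inclusion $\bk[X]\subset\cO_{X,x}$. So $\varepsilon|_A$ and $\sigma'$ define the maps $\iota$ and $\rho$ required in Lemma \ref{pre.l1} (2).
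\end{proof}

\begin{cor}\label{bir.c1}
Let $X$ be smooth and complete. If a birational family $\tau$ moves $x\in X$, then $x$ is mobile.
\end{cor}

\begin{proof}
For general $u$ the map $\tau(u,\cdot)$ is birational and regular at $x$, and the point $\tau(u,x)$ is mobile by Lemma \ref{pre.l1} (3).
\end{proof}

\begin{exa}[cf.\ \cite{KZ24b}]\label{bir.e1}
Let $X$ be a smooth cubic threefold, $P=X$, and $\tau(u,x)$ be the third point of $X$ on the line through $u$ and $x$. For every $x$ the map $u\mapsto\tau(u,x)$ is a birational involution. Hence, all points of $X$ are mobile.
\end{exa}

\section{Curves of genus one}\label{ell}

A flat projective family of integral curves of arithmetic genus one with a section $o$ in its smooth locus is given locally by a Weierstrass equation. Hence, it carries a regular involution which acts on the smooth locus of each fiber by $y\mapsto 2o-y$.

\begin{lem}\label{ell.l1}
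Let $X$ be a smooth projective variety, $o:P\to X$ be a morphism, and $\Omega\subset P\times X$ be a dense open subset. Let $C(u,y)\subset X$, $(u,y)\in\Omega$, be a flat family of integral projective curves of arithmetic genus one such that
\begin{itemize}
\item[(a)] $o(u)$ and $y$ are smooth points of $C(u,y)$;
\item[(b)] $C(u,y')=C(u,y)$ whenever $y'\in C(u,y)$ and $(u,y')\in\Omega$.
\end{itemize}
Let $x\in X$. Suppose that a dense subset of $X$ is covered by curves $C$ such that
\begin{itemize}
\item[(c)] for general $z\in C$ there is $u\in P$ with $o(u)=z$, $(u,x)\in\Omega$, and $C(u,x)=C$.
\end{itemize}
Then $x$ is mobile.
\end{lem}

\begin{proof}
Define a morphism $\tau:\Omega\to X$ by $\tau(u,y)=2o(u)-y\in C(u,y)$. Fix $(u,y)\in\Omega$. For general $y'\in C(u,y)$ both $(u,y')$ and $(u,\tau(u,y'))$ belong to $\Omega$. By (b), whenever this happens we have $\tau(u,\tau(u,y'))=y'$. So $\tau$ is a birational family. For a curve $C$ as in (c) the points $2z-x$ are dense in $C$. Hence, $\tau$ moves $x$ and Corollary \ref{bir.c1} applies.
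\end{proof}

\begin{exa}[cf.\ \cite{DKZ26a}]\label{ell.e1}
Let $X\to\PP^3$ be a double cover branched along a smooth quartic. Take $P=X$ and $o=\id$. Let $C(u,y)$ be the preimage of the line through the images of $u$ and $y$, provided these images are distinct and the line is transversal to the quartic. A general line through any given point is transversal to the quartic. Hence, all points of $X$ are mobile.
\end{exa}

\begin{nota}\label{ell.n1}
In the rest of this section $X$ is a smooth variety of dimension $n\ge 3$ of one of the following types, where the intersections have the expected dimension.

(A) A \emph{Gushel--Mukai variety}, i.e., the intersection in $\PP^{10}$ of the cone over $\Gr(2,V)$, $\dim V=5$, with a subspace $\PP^{n+4}$ and a quadric $Q$. It does not contain the vertex of the cone.

(B) A threefold $\Gr(2,V)\cap\PP^9\subset\PP^{14}$, where $\dim V=6$.

The group $\Pic X$ is generated by the hyperplane class $H$, and $-K_X=(n-2)H$. For $n=3$ these are exactly the prime Fano threefolds of genus 6 and 8, of degrees 10 and 14 \cite{Muk89, DK18, BKM25}. Let $\gamma:X\to\Gr(2,V)$ be the natural map. It is an embedding or a linear projection from a point outside $X$. So $\gamma$ is finite and the kernel of $d\gamma$ has dimension at most 1 everywhere. Let $\cU$ be the pullback of the tautological bundle, with fibers $\cU_y\subset V$. Every $\lambda\in V^*$ defines a section of $\cU^*$, whose zero scheme we denote by $C_\lambda$. Thus, $x\in C_\lambda$ if and only if $\lambda$ lies in the annihilator $\cU_x^\perp$.
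\end{nota}

\begin{lem}\label{ell.l2}
Let $n=3$ and $x\in X$. Then the set $D_x=\{y\in X\mid \cU_y\cap\cU_x\neq0\}$ has dimension at most $1$.
\end{lem}

\begin{proof}
Let $\lambda,\lambda'\in V^*$ be linearly independent. We claim that the linear form $\lambda\wedge\lambda'$ does not vanish identically on $X$. Otherwise, it can be taken as one of the linear equations in Notation \ref{ell.n1}. Its restriction to $\Gr(2,V)$ vanishes to order 2 along $G=\Gr(2,\ker\lambda\cap\ker\lambda')$. In case (A) the cone over $G$ is a $\PP^3$, and the remaining three equations of $X$ have a common zero on it. In case (B) we have $\dim G=4$, and the remaining four equations have a common zero on $G$. In both cases we get a singular point of $X$, which proves the claim.

Now take linearly independent $\lambda_1,\lambda_2,\lambda_3\in\cU_x^\perp$. By the claim $\lambda_1\wedge\lambda_2$ and $\lambda_1\wedge\lambda_3$ define two distinct hyperplane sections of $X$. Both contain $D_x$, and both are integral because $H$ generates $\Pic X$.
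\end{proof}

\begin{lem}\label{ell.l3}
Let $n=3$ and $x\in X$. For general $\lambda\in\cU_x^\perp$ the scheme $C_\lambda$ is an integral curve which is smooth at $x$ and is not contained in $D_x$. These curves cover a dense subset of $X$.
\end{lem}

\begin{proof}
For $\xi\in T_xX$ we view $d\gamma(\xi)$ as a linear map $\cU_x\to V/\cU_x$. The differential at $x$ of the section defined by $\lambda\in\cU_x^\perp$ is
\[T_xX\to\cU_x^*,\qquad \xi\mapsto\lambda\circ d\gamma(\xi).\]
Assume that all these maps have rank at most 1. They form a linear space, so either they all vanish on one hyperplane of $T_xX$, or their images lie in one line. The first option is impossible since $\dim\ker d\gamma\le1$. In the second case there is a nonzero $v\in\cU_x$ killed by all $d\gamma(\xi)$. Then the embedded tangent space $\mathbf T\simeq\PP^3$ of $X$ at $x$ lies in the linear space $\PP(v\wedge V)\subset\Gr(2,V)$ in case (B), and in the cone over it in case (A). Hence, $X$ contains $\mathbf T$ or $\mathbf T\cap Q$. This is absurd, because the degree of every surface in $X$ is divisible by $\deg X$. Thus, for general $\lambda$ the scheme $C_\lambda$ is a smooth curve near $x$.

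Let $\PP^m=\PP(\cU_x^\perp)$, so $m\in\{2,3\}$, and let $I\subset X\times\PP^m$ be the total space of the family $C_\lambda$. It is the zero scheme of a section of a bundle of rank 2. So all its components have dimension at least $m+1$. Over $X\setminus D_x$ it is a $\PP^{m-2}$-bundle. Its fibers over $D_x$ have dimension $m-1$, except over the finite set $\gamma^{-1}(\gamma(x))$, where they have dimension $m$. By Lemma \ref{ell.l2} the part of $I$ over $D_x$ has dimension at most $m$. Hence, $I$ is an irreducible local complete intersection of dimension $m+1$ which dominates $X$.

The generic fiber of $I\to\PP^m$ is an irreducible Cohen--Macaulay curve with the smooth rational point $x$. Therefore, it is geometrically integral, and the lemma follows.
\end{proof}

\begin{thm}\label{ell.t1}
All points of a variety $X$ from Notation \ref{ell.n1} are mobile.
\end{thm}

\begin{proof}
Let $P$ be the variety of triples $u=(z,V',\Lambda)$, where $z\in X$, $V'\subset V$ is a subspace of codimension 3 containing $\cU_z$, and $\Lambda\subset H^0(X,\cO_X(H))$ is an $(n-2)$-dimensional space of sections vanishing at $z$. It is a tower of Grassmann bundles over a Fano variety, so it is rationally connected. Put $o(u)=z$.

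Suppose that $\cU_y\cap V'=0$ and that not all sections in $\Lambda$ vanish at $y$. Let $\lambda$ be an equation of the hyperplane $V'\oplus\cU_y$, and let $\Lambda_y\subset\Lambda$ consist of the sections vanishing at $y$. Define $C(u,y)$ as the zero scheme of $\Lambda_y$ on $C_\lambda$. It contains $z$ and $y$. Let $\Omega$ be the open set of pairs $(u,y)$ for which $C(u,y)$ is defined and is an integral curve smooth at $z$ and $y$. Such a curve is the zero scheme of a regular section of $\cU^*\oplus\cO_X(H)^{n-3}$. So the family is flat over $\Omega$, and by adjunction the curves have arithmetic genus one. Conditions (a) and (b) of Lemma \ref{ell.l1} hold by construction.

Let $x\in X$. By Bertini's theorem a general $(n-3)$-dimensional space $\Lambda_0$ of linear forms vanishing at $x$ cuts out a smooth threefold $X_0\ni x$ of the same type as $X$. These threefolds cover a dense subset of $X$. Let $C\subset X_0$ be the curve given by Lemma \ref{ell.l3} for a general $\lambda\in\cU_x^\perp$, and let $z$ be a smooth point of $C$ with $\cU_z\cap\cU_x=0$. Choose $V'\supset\cU_z$ with $V'\oplus\cU_x=\ker\lambda$. Let $\Lambda$ be spanned by $\Lambda_0$ and a section vanishing at $z$ but not at $x$. For $u=(z,V',\Lambda)$ we get $C(u,x)=C$ and $(u,x)\in\Omega$. Thus, $\Omega$ is nonempty and condition (c) holds.
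\end{proof}

Together with Proposition \ref{pre.p2} this proves Theorem \ref{int.t5}.

\section{The case of conic bundles}\label{con}

We treat a slightly larger class of bases than in Theorem \ref{int.t4}, since the base $\PP^1\times\PP^1$ is needed later.

\begin{nota}\label{con.n1}
Let $S\subset\PP^N$ be a smooth nondegenerate variety of dimension $n\ge2$ and of minimal degree $e=N-n+1$, for instance $\PP^n$ or a quadric. Its smooth curve sections are rational normal curves of degree $e$. Let $\pi:X\to S$ be a flat conic bundle with smooth $X$. That is, $X$ is given in the projectivization of a vector bundle of rank 3 by a quadratic form, with values in a line bundle, which does not vanish identically on any fiber. Let $\Delta\subset S$ be the discriminant divisor. We assume that
\begin{equation}\label{con.eq1}
\deg\Delta\le e+7.
\end{equation}
Given $x\in X$, put $p=\pi(x)$ and let $\ell\simeq\PP^1$ be the section of $S$ by $n-1$ general hyperplanes through $p$. Let $\mu$ be the intersection multiplicity of $\ell$ and $\Delta$ at $p$.
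\end{nota}

The next fact is standard (cf.\ \cite[Chapter I]{Bea77}).

\begin{lem}\label{con.l1}
Outside $p$ the curve $\ell$ meets $\Delta$ transversely. Over $\ell\setminus p$ the surface $\pi^{-1}(\ell)$ is smooth and its degenerate fibers are pairs of lines. For the fiber $F=\pi^{-1}(p)$ one of the following holds.
\begin{itemize}
\item[(0)] $\mu=0$ and $F$ is smooth.
\item[(1)] $\mu=1$, $F$ is a pair of lines, and $\pi^{-1}(\ell)$ is smooth.
\item[(2)] $\mu=2$, $F$ is a double line, and $\pi^{-1}(\ell)$ has exactly two singular points. They are of type $A_1$ and differ from $x$.
\end{itemize}
\end{lem}

\begin{proof}
Near a point $q\in S$ at which the quadratic form has rank 2, it can be written as $a_0x_0^2+a_1x_1^2+\delta x_2^2$ with units $a_i$. Smoothness of $X$ means that $\delta\notin\fm_q^2$. So $\Delta$ is smooth at $q$, and the preimage of a curve transversal to $\Delta$ at $q$ is smooth over $q$.

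Near a point $q$ of rank 1 the form is $a_0x_0^2+g(x_1,x_2)$, where the coefficients of $g$ lie in $\fm_q$. Now smoothness of $X$ means that the linear system of binary forms $\partial_\xi g$, $\xi\in T_qS$, has no base points. Hence, the locus of rank 1 has codimension at least 2. Furthermore, for general $\xi$ the form $\partial_\xi g$ has two distinct roots, which avoid any given point. Over a smooth curve through $q$ with tangent vector $\xi$ and local parameter $t$ the equation becomes $a_0x_0^2+t\,\partial_\xi g+O(t^2)=0$. This gives case (2), and the rest follows from Bertini's theorem.
\end{proof}

Recall that an \emph{elementary transformation} at a point of a smooth fiber is the blowup of this point followed by the contraction of the proper transform of the fiber. The anticanonical pencil on a conic bundle surface with seven degenerate fibers underlies the unirationality theorem of Koll\'ar and Mella \cite{KM17}. We need a model on which this pencil is well placed with respect to a prescribed point.

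\begin{lem}\label{con.l2}
Let $\Sigma\to\PP^1=\A^1\cup\infty$ be a projective surface fibered in conics with a smooth fiber over $\infty$, and let $x\in\Sigma$ lie over $p\in\A^1$. Suppose that the fibers and the singularities of $\Sigma$ are as in Lemma \ref{con.l1}. Suppose also that the number $d$ of degenerate fibers, with a double line counted twice, is at most $7$. Let $\Sigma^\circ\subset\Sigma$ be a dense open subset lying over $\A^1$.

Then a sequence of elementary transformations followed by a sequence of blowups, all with centers over $\infty$, produces a surface $\Sigma'$ whose smooth locus contains a smooth elliptic curve $C\in|-K_{\Sigma'}|$ such that
\begin{itemize}
\item[(i)] $x\in C$ and $\cO_C(C)\simeq\cO_C(o)$ for a point $o\ne x$;
\item[(ii)] the point $2o-x$ of $C$ belongs to $\Sigma^\circ$;
\item[(iii)] the involution $y\mapsto2o-y$ does not preserve the divisor class of a fiber of the double cover $C\to\PP^1$.
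\end{itemize}
\end{lem}

\begin{proof}
Let $T\subset\A^1$ consist of $p$ and the points with degenerate fibers, and let $F$ be the fiber over $p$. We call $x$ \emph{critical} if it is a singular point of the scheme $F$.

Choose an elliptic curve $C$ with points $c,c'$ such that $c'-c$ is not torsion, and a double cover $C\to\PP^1$ whose fiber over $\infty$ is $c+c'$. After an affine transformation of $\A^1$ we can suppose that the cover is unramified over $T\setminus p$, and that it is ramified over $p$ exactly when $x$ is critical. The affine curve $C^\circ=C\setminus\{c,c'\}$ has an equation $z^2=g(t)$, which gives a closed embedding $C^\circ\subset W:=\A^1\times\PP^1$ over $\A^1$.

{\em Step 1. Embedding of $C^\circ$ in $\Sigma$.} Let $\tilde\Sigma$ be the minimal resolution of $\Sigma$. Its part over $\A^1$ is obtained from $W$ by $d$ blowups. A pair of lines over $t\in T$ arises from the blowup of a point $w_t$. If $F$ is such a fiber and $x$ is not critical, we choose the contracted component to be the one that does not contain $x$.

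If $F$ is a double line, then the fiber of $\tilde\Sigma$ over $p$ is $G_1+2G+G_2$ with $G^2=-1$ and $G_i^2=-2$. It arises from the blowup of a point $w_p$ followed by the blowup of the node of the resulting fiber. Let $(t,z)$ be product coordinates on $W$ centered at $w_p$. Then $t/z^2$ is a coordinate on $G$, and $x$ corresponds to a value $a\neq0,\infty$.

The evaluation map from $\mathrm{SL}_2(\bk[t])$ to $\prod_{t\in T'}\mathrm{SL}_2(\bk)$ is surjective for every finite $T'\subset \A^1$. Hence, after an automorphism of $W$ over $\A^1$ we can suppose that
\begin{itemize}
\item $C^\circ$ contains all the points $w_t$;
\item $C^\circ$ contains the image of $x$ if $x$ is not critical;
\item $C^\circ$ has the equation $t=az^2+O(z^3)$ at $w_p$ if $F$ is a double line;
\item $C^\circ$ contains a point of $\Sigma^\circ$ lying over $\A^1\setminus T$.
\end{itemize}
The proper transform of $C^\circ$ is isomorphic to $C^\circ$ and contains $x$. (If $x$ is the node of a pair of lines, this holds because $C^\circ$ is tangent to the fiber at $w_p$.) It has intersection number 1 with each component of each pair of lines. In the case of a double line it has intersection number 1 with $G$ and is disjoint from $G_1$ and $G_2$. In particular, $C^\circ$ is embedded in the smooth locus of $\Sigma$.

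{\em Step 2. The curve becomes anticanonical.} The closure of $C^\circ$ has two smooth branches over $\infty$, both transversal to the fiber. If they meet, the elementary transformation at their common point lowers their intersection multiplicity by 1. After several such transformations $C$ is embedded in the resulting surface, which we still call $\Sigma$.

By Step 1 the divisor $C+K_{\tilde\Sigma}$ has intersection number zero with every component of every fiber. So it is linearly equivalent to $r$ times a fiber for some integer $r$. By adjunction $0=(C+K_{\tilde\Sigma})\cdot C=2r$. Since the resolution is crepant, $C\in|-K_\Sigma|$ and $C^2=K_{\tilde\Sigma}^2=8-d\ge1$.

{\em Step 3. Choice of $o$.} The elementary transformation at $c$ keeps $C$ smooth and anticanonical. It twists $\cO_C(C)$ by $\cO_C(c'-c)$, because the contracted curve meets $C$ transversely at $c'$. Perform this transformation $m$ times. Then blow up $7-d$ times the point $c$ of the successive proper transforms of $C$. On the resulting surface $\Sigma'$ the curve $C$ is anticanonical and $\cO_C(C)\simeq\cO_C(o)$, where
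\[o=o_0+m(c'-c)\]
and $o_0\in C$ does not depend on $m$. Condition (iii) means that the divisors $4o$ and $2c+2c'$ are not linearly equivalent. The set $C\setminus\Sigma^\circ$ is finite and $c'-c$ is not torsion. Therefore, (i)--(iii) hold for all sufficiently large $m$.
\end{proof}

\begin{prop}\label{con.p1}
Let Notation \ref{con.n1} hold and $X^\circ\subset X$ be a dense open subset. There are a rational map $\psi:S\dashrightarrow\PP^{n-1}$ and a birational involution $j$ of $X$ such that
\begin{itemize}
\item[(i)] $\psi$ is regular and smooth at $p$, its fiber near $p$ is $\ell$, and $\psi\circ\pi\circ j=\psi\circ\pi$;
\item[(ii)] $j$ is regular at $x$ and $j(x)\in X^\circ$;
\item[(iii)] $j$ does not map a general fiber of $\pi$ to a fiber of $\pi$.
\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1. A family of surfaces.} Since $\ell$ is general, $\pi^{-1}(\ell)$ meets $X^\circ$. Choose distinct points $q_1,\dots,q_e\in\ell\setminus p$ with as many of them on $\Delta$ as possible. They are cut out on $\ell$ by a hyperplane. Together with the $n-1$ hyperplanes defining $\ell$, it gives a map $\psi:S\dashrightarrow\PP^{n-1}$ whose base scheme is the reduced set $\{q_1,\dots,q_e\}$. On the blowup of this set $\psi$ is a morphism. The exceptional divisors $E_i$ are its sections, and $\ell$ is its smooth fiber over a point $b_0$.

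Over a neighborhood $B$ of $b_0$, which we shrink freely, the blowup is isomorphic to $B\times\PP^1$ with $E_1=B\times\infty$. Let $\cX\to B\times\PP^1$ be the pullback of $\pi$. The natural map $\cX\to X$ is an open embedding outside the preimage of $\bigcup E_i$. The morphism $\cX\to B$ is flat and projective with fiber $\pi^{-1}(\ell)$ over $b_0$, and it is smooth at the smooth points of this fiber.

The part of $\cX$ over $E_i$ is the product $B\times\pi^{-1}(q_i)$. If $q_i\in\Delta$, it consists of two families of $(-1)$-curves, and we contract one of them. In coordinates, the conic bundle is given there by $x_1x_2+t\,g(x_0,x_1,x_2)=0$, where $t$ is an equation of $E_i$ and $g(1,0,0)$ is a unit. The contraction is the substitution $x_1=tx_1'$ followed by division by $t$.

After these contractions the part of $\cX$ over $E_1$ is $B\times\PP^1$ in all cases. The fiber $\Sigma$ over $b_0$ now has
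\[d=\deg\Delta-\min(e,\deg\Delta-\mu)=\max(\deg\Delta-e,\mu)\]
degenerate fibers, counted as in Lemma \ref{con.l2}. By \eqref{con.eq1} we have $d\le7$.

Apply Lemma \ref{con.l2}, taking for $\Sigma^\circ$ the part of $X^\circ$ over $\ell\setminus\{q_1,\dots,q_e\}$. All the transformations in that lemma extend to the family. Indeed, each center lies on the fiber over $\infty$ or on the last exceptional curve. By induction this curve is the special fiber of a divisor isomorphic to $B\times\PP^1$. So the center extends to a section over $B$. We blow up this section and, in the case of an elementary transformation, contract as above. We obtain a flat projective Gorenstein family $\cX'\to B$ with fiber $\Sigma'$ over $b_0$. Outside the preimage of $\bigcup E_i$ it is still an open subset of $X$.

{\em Step 2. The involution.} The surface $\Sigma'$ is rational with at most $A_1$-singularities, so $H^1(\cO_{\Sigma'})=0$. The exact sequence
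\[0\to\cO_{\Sigma'}\to\cO_{\Sigma'}(-K_{\Sigma'})\to\cO_C(o)\to0\]
gives $h^0(-K_{\Sigma'})=2$ and $h^1(-K_{\Sigma'})=0$. By cohomology and base change there are sections $s_0,s_1$ of $\omega_{\cX'/B}^{-1}$ such that $s_0|_{\Sigma'}$ has the divisor $C$ and $s_1|_C$ has the divisor $o$. They form local coordinates on $\Sigma'$ at $o$ and have no other common zeros on $\Sigma'$. Hence, near $b_0$ their common zero scheme $O$ is finite and \'etale of degree one over $B$, i.e., it is a section.

Let $\cC\subset\cX'\times\A^1$ be given by $s_0=\lambda s_1$, where $\lambda$ is the coordinate on $\A^1$. The fiber of the projective morphism $\cC\to B\times\A^1$ over $(b_0,0)$ is $C$, and the morphism is smooth along $C$. Thus, over a neighborhood of $(b_0,0)$ we get a smooth family of elliptic curves with the zero section $O\times\A^1$. The projection $\cC\to\cX'$ is an isomorphism over the set $\{s_1\ne0\}$, which contains $x$. Therefore, the inversion on $\cC$ defines a birational involution $j$ of $\cX'$ over $B$. It is regular at $x$, and $j(x)=2o-x\in\Sigma^\circ$. Viewing $j$ as an involution of $X$ we get (i) and (ii).

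Assume that (iii) fails. Then on a general member of $\cC$ the inversion preserves the class of a fiber of the projection to $\PP^1$. In a smooth projective family of curves this is a closed condition. So it holds on $C$, contrary to Lemma \ref{con.l2} (iii).
\end{proof}

\begin{thm}\label{con.t1}
All points of a conic bundle $X$ from Notation \ref{con.n1} are mobile.
\end{thm}

\begin{proof}
By Proposition \ref{con.p1} (ii) and Theorem \ref{bir.t1} it suffices to find a dense open set of mobile points.

Let $M\ne0$ be a skew-adjoint endomorphism of the quadratic space over $\bk(S)$ that defines the generic fiber of $\pi$. The orthogonal transformations $g_t=(1+tM)(1-tM)^{-1}$ form a one-parameter family of birational self-maps of $X$ with $g_0=\id$. Its derivative at $t=0$ is a nonzero rational vector field $\xi$ tangent to the fibers of $\pi$.

Fix a point $x\in X$. Apply Proposition \ref{con.p1} to $n$ general curves $\ell_1,\dots,\ell_n$ through $p=\pi(x)$, and let $\psi_i$, $j_i$ be the resulting maps. By (i) and (iii), at a general point of $X$ the vector $d\pi(j_{i*}\xi)$ is nonzero and spans $\ker d\psi_i$. The $n$ lines $\ker d\psi_i$ are independent at $p$ and, hence, at a general point of $S$. So $\xi,j_{1*}\xi,\dots,j_{n*}\xi$ span $T_yX$ for general $y$. This means that the birational family
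\[g_{t_0}\circ(j_1g_{t_1}j_1)\circ\dots\circ(j_ng_{t_n}j_n),\qquad (t_0,\dots,t_n)\in\A^{n+1}\subset\PP^{n+1},\]
moves a general point. It remains to apply Lemma \ref{pre.l1} (3).
\end{proof}

For $S=\PP^n$ we have $e=1$, and Proposition \ref{pre.p2} yields Theorem \ref{int.t4}.

\section{Main Theorem}\label{main}

One more family has to be considered. We use its classical conic bundle models \cite[Chapter I]{Bea77}.

\begin{prop}\label{main.p1}
All points of a smooth complete intersection $X\subset\PP^6$ of three quadrics are mobile.
\end{prop}

\begin{proof}
Let $Q_\lambda$, $\lambda\in\PP^2$, be the net of quadratic forms defining $X$, and let $B_\lambda$ be their polar forms. Since $X$ is smooth, $\PP(\ker B_\lambda)$ is disjoint from $X$. In particular, $\dim\ker B_\lambda\le2$. Let $L\subset X$ be a line spanned by vectors $v_1,v_2$. Put
\[Z_L=\{(\lambda,\Pi)\mid \Pi\text{ is a plane and }L\subset\Pi\subset\{Q_\lambda=0\}\}\subset\PP^2\times\PP^4.\]
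The fiber of $Z_L$ over $\lambda$ is the conic defined by $Q_\lambda$ on the three-dimensional space $\langle v_1,v_2\rangle^\perp/\langle v_1,v_2\rangle$. The radical of this form is the isomorphic image of $\ker B_\lambda$. So $Z_L\to\PP^2$ is a flat conic bundle whose discriminant is the curve $\det B_\lambda=0$ of degree 7.

For $\Pi=\langle L,y\rangle$ the equations of $Z_L$ are $B_\lambda(v_1,y)=B_\lambda(v_2,y)=Q_\lambda(y)=0$. At a singular point of a fiber we can take $y\in\ker B_\lambda$. There the first two equations have independent differentials in $y$. The third one has zero differential in $y$, and its differential in $\lambda$ is nonzero because $y\notin X$. Thus, $Z_L$ is smooth, and all its points are mobile by Theorem \ref{con.t1}.

For $y\in X\setminus L$ let $M(y)$ be the $2\times3$ matrix of the linear map $\lambda\mapsto(B_\lambda(v_1,y),B_\lambda(v_2,y))$. Its kernel consists of the quadrics containing $\langle L,y\rangle$. Restricting the net to this plane we see that $\rk M(y)\le1$ exactly when $y$ lies on a line in $X$ that meets $L$. Otherwise, $\langle L,y\rangle\cap X=L\cup\{y\}$. Lines do not cover $X$ since their anticanonical degree is 1. So the formula
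\[\varphi_L(y)=(\ker M(y),\langle L,y\rangle)\]
defines an injective morphism from the dense open set $\{\rk M=2\}$ to $Z_L$. Hence, $\varphi_L$ is birational.

{\em Claim.} Only finitely many lines in $X$ meet $L$.

Otherwise, some of them sweep out an irreducible surface $D$. It is contained in the zero set of a nonzero $2\times2$ minor of $M$, so $D\in|aH|$ with $a\in\{1,2\}$, where $H$ is the hyperplane class. Let $E$ be the exceptional divisor of the blowup of $L$, and let $aH-bE$ be the class of the proper transform of $D$. The projection from $L$ is given by $|H-E|$ and contracts $D$ to a curve. Since $H^3=8$, $H^2E=0$, $HE^2=-1$ and $E^3=1$, we get
\[0=(H-E)^2(aH-bE)=7a-3b.\]
This is impossible, which proves the Claim.

By the Claim only finitely many lines in $X$ pass through a given point $x$, and only finitely many lines meet those. On the other hand, $X$ contains infinitely many lines \cite[Chapter 4]{IP99}. So we can choose $L$ disjoint from all lines through $x$. Then $\varphi_L$ is regular at $x$, and $x$ is mobile by Theorem \ref{bir.t1}.
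\end{proof}

\begin{proof}[Proof of Theorem \ref{int.t3}]
By Theorem \ref{bir.t1} and Proposition \ref{pre.p2} it suffices to show that all points of $X$ are mobile. For rational $X$ this is Example \ref{pre.e1}. By the classification (\cite{MM81} and \cite[Chapter 12]{IP99}; see also \cite[Section 2]{HT19}) an irrational smooth Fano threefold belongs either to one of the five excluded families or to one of the twelve families listed below.

(1) Cubic threefolds and quartic double solids. These are Examples \ref{bir.e1} and \ref{ell.e1}.

(2) Families 2.3, 2.5 and 2.11. These are blowups of the threefolds from (1) along smooth curves, and Theorem \ref{bir.t1} applies.

(3) Prime Fano threefolds of genus 5. These are intersections of three quadrics, and Proposition \ref{main.p1} applies.

(4) Prime Fano threefolds of genus 6 and 8. Here Theorem \ref{ell.t1} applies.

(5) Family 2.2, which consists of the double covers of $\PP^1\times\PP^2$ branched in bidegree $(2,4)$. These are flat conic bundles over $\PP^2$ with $\deg\Delta=8$.

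(6) Families 2.6 and 2.8. They consist of the divisors of bidegree $(2,2)$ in $\PP^2\times\PP^2$ and of the double covers, branched along anticanonical divisors, of the flag threefold and of the blowup of $\PP^3$ at a point. All of them are flat conic bundles over $\PP^2$ with $\deg\Delta=6$.

(7) Family 3.1, which consists of the double covers of $(\PP^1)^3$ branched in tridegree $(2,2,2)$. These are flat conic bundles over a smooth quadric surface with $\Delta$ of bidegree $(4,4)$, so that $e=2$ and $\deg\Delta=8$.

In cases (5)--(7) inequality \eqref{con.eq1} holds, and Theorem \ref{con.t1} concludes the proof.
\end{proof}

The sprays of Proposition \ref{pre.p2} are defined along complete rational curves. As in \cite{AKZ24, Kal24, DKZ26a}, this gives ellipticity of punctured cones.

\begin{cor}\label{main.c1}
Let $X$ be a projective variety from Theorem \ref{int.t3}, \ref{int.t4} or \ref{int.t5}, and let $\cD$ be an ample or anti-ample line bundle on $X$. Then the associated principal $\G_m$-bundle $Y\to X$ is elliptic.
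\end{cor}

\begin{proof}
All points of $X$ are mobile. Let $s:U\times\PP^1\to X$ be as in Proposition \ref{pre.p2}, with nonzero velocity at $x$. After shrinking $U$, the bundle $s^*\cD$ is the pullback of $\cO_{\PP^1}(m)$ for some $m\ne0$. Its trivializations over $\PP^1\setminus\{\infty\}$ and $\PP^1\setminus\{1\}$ lift $s$ to two local sprays on $Y|_U$, with parameters $t$ and $t/(1-t)$. These lifts differ by the factor $(1-t)^{m}$. So their velocities project to the velocity of $s$ and differ by a nonzero vertical vector. Now Proposition \ref{pre.p1} applies to $Y$.
\end{proof}

Gromov's problem in general remains open. Theorem \ref{int.t3} singles out the following test case, in which unirationality is classical but we do not know a single nonconstant local spray.\\

{\bf Question 2.} {\em Is a general intersection of a quadric and a cubic in $\PP^5$ elliptic?}

\end{document}
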